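\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathfrak{U}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Col}{\mathsf{Col}}
\newcommand{\Ext}{\mathsf{Ext}}

\title[Guards and Colours]{Guards and Colours: \\ Dichotomy Theorems for Guarded Monotone SNP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guarded monotone SNP is a fragment of existential second-order logic. It expresses that the tuples of a structure can be coloured so as to avoid finitely many patterns. It contains all finite-domain constraint satisfaction problems, and Bienvenu, ten Cate, Lutz and Wolter asked whether it shares their complexity dichotomy. We prove that it does over every vocabulary of arity at most two. In particular, every edge-colouring problem with finitely many forbidden patterns is in P or NP-complete. For vocabularies of arbitrary arity, we prove the dichotomy when the input may be partially coloured. Tractability is governed by the polymorphisms of one finite structure. The hardness proofs assign a least support to each failure of the tractability condition, and use this support to decide which elements the gadgets of a reduction must share.
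\end{abstract}

\maketitle

\section{Introduction}

Abramsky and Shah \cite{AS} set out to connect the structural methods of semantics with questions of expressiveness and complexity. They work with relational structures and homomorphisms, and describe logical resources by comonads which replace a structure with a tree-like cover. Among the logics they propose for further study are the guarded fragment and existential second-order logic.

These two meet in \emph{guarded monotone SNP}, or GMSNP. Its properties are closed under inverse homomorphisms, and its complements are the Boolean conjunctive-query problems, with unions, mediated by guarded ontologies \cite{BCLW}. The basic question about its power is whether it has a P versus NP-complete dichotomy. We answer this question for graphs and all other structures of arity two, and answer its precoloured form in every arity.

\subsection*{Note on the presentation}
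Covers which are locally tree-like are our main constructions, but we do not need their comonadic form. The published results on which we rely are stated in Section~\ref{sec:back}.

\subsection*{The setting}
Fix a finite relational vocabulary $\sigma$ and a finite set of colours. A \emph{fact} of a structure is an atomic statement $R(\bar a)$ which holds in it. A \emph{colouring} gives each fact a colour. Let $\FF$ be a finite set of finite connected coloured structures, the \emph{patterns}. A colouring is \emph{$\FF$-free} if no pattern has a colour-preserving homomorphism into it. We study two problems in NP.
\begin{itemize}
\item $\Col(\FF)$: does a given finite $\sigma$-structure have an $\FF$-free colouring?
\item $\Ext(\FF)$: does a given partial colouring extend to an $\FF$-free one?
\end{itemize}
For example, one may ask for a two-colouring of the edges of a graph with no monochromatic triangle. Colours on elements are covered as well: add a unary symbol which holds of every element of every pattern.

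These are Madelaine's $\mathrm{MMSNP}_2$ problems \cite{Mad}, and GMSNP has the same expressive power as $\mathrm{MMSNP}_2$ \cite{BCLW}. Avoiding a disconnected pattern means avoiding one of its components. Thus every GMSNP sentence defines a finite union of problems $\Col(\FF)$ over the same vocabulary.

\subsection*{Earlier work}
When only elements are coloured we obtain the logic MMSNP. Its dichotomy follows from the work of Feder and Vardi \cite{FV}, Kun \cite{Kun}, Bulatov \cite{Bul} and Zhuk \cite{Zhuk}. Bodirsky, Madelaine and Mottet \cite{BMM} gave an algebraic proof which passes through precoloured problems.

The question for GMSNP is posed in \cite{BCLW}, and falls within the scope of the Bodirsky--Pinsker conjecture on infinite-domain constraint satisfaction \cite{BKS}. To our knowledge, it has been answered only for particular kinds of pattern. These include orientations avoiding a set of tournaments \cite{BG}, and edge-colourings avoiding certain families of cliques and odd cycles \cite{BMP}. The latter paper, by Barsukov, Mottet and Perinti, is the closest to ours. It too treats the precoloured problem separately, and uses Ramsey theory to remove the precolouring.

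\subsection*{Main Results}
We place no restriction on the patterns.

\begin{theorem}\label{thm:binary}
Over a vocabulary of arity at most two, every problem $\Col(\FF)$, and every problem defined by a GMSNP sentence, is in P or NP-complete.
\end{theorem}

\begin{theorem}\label{thm:ext}
Over any finite vocabulary, every problem $\Ext(\FF)$ is in P or NP-complete.
\end{theorem}

Both results come from one criterion. In Section~\ref{sec:states} we associate with $\FF$ a finite system of \emph{core states}.

\begin{theorem}\label{thm:main}
If the core states of $\FF$ have a canonical cyclic polymorphism, then $\Col(\FF)$ is in P. Otherwise $\Ext(\FF)$ is NP-hard, and so is $\Col(\FF)$ if all arities are at most two.
\end{theorem}

We do not settle the dichotomy for $\Col(\FF)$ in arity three or more.

The tractable half is the reduction to types of Bodirsky and Mottet \cite{BM}. The difficulty in the converse is that facts, unlike variables, share elements, and a colour need not be transportable from one fact to a distant one. We measure this by giving the elements names in $\QQ$. A failure of the criterion then has a least \emph{support} $K \subseteq \QQ$. We show that the failure persists among the tuples containing $K$, even when all other tuples are precoloured, and that among these tuples it can be transported freely (Section~\ref{sec:support}). This gives Theorem~\ref{thm:ext} (Section~\ref{sec:hard1}). In arity two we then simulate the precolouring, using the girth Ramsey theorem (Sections~\ref{sec:restore} and~\ref{sec:hard2}).

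\section{Background}\label{sec:back}

\subsection{Notational preliminaries}
A structure has \emph{girth greater than $g$} if the incidence multigraph of its elements and facts has no cycle through at most $g$ facts. Distances are measured in the Gaifman graph. A finite structure is a \emph{core} if all its endomorphisms are automorphisms.

An operation $f$ is \emph{idempotent} if $f(x,\dots,x)=x$. It is \emph{cyclic} if it has arity at least two and is invariant under cyclic shifts of its arguments. A \emph{projective subfactor} of an algebra is a subuniverse $S$, with a congruence $\theta$ having two classes, such that every operation acts on $S/\theta$ as a projection.

\subsection{Universal structures and Ramsey theorems}
In the next theorem, (1) and (2) are due to Cherlin, Shelah and Shi \cite{CSS}; item (2) expresses $\omega$-categoricity and model-completeness. Item (3) is due to Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN}; see also \cite{BMM}.

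\begin{theorem}\label{thm:univ}
For every finite set $\mathcal G$ of finite connected structures over a finite relational vocabulary, there is a countable structure $\UU$ with the following properties.
\begin{enumerate}
\item A finite structure embeds in $\UU$ iff no member of $\mathcal G$ maps homomorphically to it.
\item The automorphism group of $\UU$ has finitely many orbits on tuples of each length. Every tuple lies in a finite substructure, called a \emph{witness}, all of whose embeddings in $\UU$ send the tuple into its own orbit.
\item Let $B$ be a finite substructure with a linear order, and let $k,d \geq 1$. There is a finite linearly ordered substructure $H$ such that, for every $d$-colouring of the tuples of $H$ of length at most $k$, some order-preserving embedding $B \to H$ sends increasing tuples of the same orbit to tuples of the same colour.
\end{enumerate}
\end{theorem}

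A family of copies of a graph is a \emph{forest of copies} if it can be listed so that each copy meets the union of its predecessors in at most one vertex, or in an edge which it shares with one of them.

\begin{theorem}[Reiher and R\"odl \cite{RR}]\label{thm:girth}
For every graph $F$ and all $d,g$, there is a graph with a family of copies of $F$ such that every $d$-colouring of the edges makes some copy in the family monochromatic, and every subfamily of at most $g$ copies is contained in a subfamily which is a forest of copies.
\end{theorem}

\subsection{Constraint satisfaction}

\begin{theorem}\label{thm:csp}
\begin{enumerate}
\item The constraint satisfaction problem of a finite structure with a cyclic polymorphism is in P \cite{Bul,Zhuk}.
\item A finite idempotent algebra with no projective subfactor has a cyclic term of every prime arity exceeding its size \cite{BJK,BK}. If finitely many finite idempotent algebras of one signature each have a cyclic term of arity $p$, so does their product \cite{BKMMN}.
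\item For every $g$, the constraint satisfaction problem of a finite structure reduces in polynomial time to its restriction to instances of girth greater than $g$ \cite{Kun}.
\end{enumerate}
\end{theorem}

The following is a form of the sparse incomparability lemma \cite{FV}. Its last part is modelled on Ne\v{s}et\v{r}il and Zhu \cite{NZ}.

\begin{lemma}\label{lem:cover}
Let $\LL$ be a finite structure with universe $L$, let $g \geq 2$, and let $\delta>0$. For all large $n$ there is a structure $\Phi$ on $L \times \{1,\dots,n\}$ of girth greater than $g$ such that the projection $\pi$ is a homomorphism, every lift of a unary fact is present, and:
\begin{enumerate}
\item if $R(c_1,\dots,c_j)$ holds in $\LL$ and $U_i \subseteq \pi^{-1}(c_i)$ have size at least $\delta n$, then $\Phi$ has a fact $R(v_1,\dots,v_j)$ with $v_i \in U_i$;
\item two elements can be chosen in each fibre so that all the chosen elements are at pairwise distance greater than $g$;
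\item if $\LL$ is a core and no fact of $\LL$ has a repeated entry, then every homomorphism $\Phi \to \LL$ is $e \circ \pi$ for an automorphism $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Delta = n^{1/(3g)}$, and let $k$ bound the arities. Include each lift with distinct entries of each $j$-ary fact, $j \geq 2$, independently with probability $\Delta/n^{j-1}$. The following hold with probability tending to $1$.

There are at most $n^{1/2}$ cycles of length at most $g$, since $O(\Delta^g)$ are expected. The facts of two such cycles never share an element, since $O(\Delta^{2g}/n)$ such pairs are expected. By Chernoff's bound, each element lies in $(1+o(1))\Delta$ lifts of each non-unary fact at each appropriate position, and all choices of sets in (1) contain $\Omega(n\Delta)$ lifts when $j \geq 2$. Finally, for some $\delta_0>0$ depending only on $\LL$:
\begin{itemize}
\item[$(*)$] if $0<|X| \leq \delta_0 n$, fewer than $|X|\Delta/(3k)$ facts have two entries in $X$.
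\end{itemize}
Indeed, the expected number of such facts is $O(|X|^2\Delta/n)$. So $(*)$ fails at $X$ with probability at most $(C|X|/n)^{|X|\Delta/(3k)}$ for a constant $C$, and for small $\delta_0$ the sum over all $X$ tends to $0$.

Delete one fact from each short cycle. Each element loses at most one fact, so the girth condition and (1) hold. Balls of radius $g$ have size $o(n)$, which gives (2).

For (3), we may assume $\delta \leq \delta_0/|L|^2$. Let $h : \Phi \to \LL$. Choose for each fibre a value which $h$ takes at least $\delta n$ times on it. By (1), each such choice is an endomorphism, hence a bijection. Two bijections cannot differ at exactly one point, so the choice is unique. Composing with an automorphism, assume it is the identity. Then $X = \{v : h(v) \neq \pi(v)\}$ has size at most $\delta_0 n$. If $X$ is non-empty, $(*)$ gives $v \in X$ such that every fact containing $\pi(v)$ has a lift through $v$ with no other entry in $X$. The map sending $\pi(v)$ to $h(v)$ and fixing all other elements is then a non-injective endomorphism, a contradiction.
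\end{proof}

\section{States and Polymorphisms}\label{sec:states}

Fix $\FF$. Let $r \geq 2$ bound the arities in $\sigma$, and let $m$ be $r$ times the largest size of a pattern. We assume that $\FF$ is non-empty and that each pattern has a fact, as otherwise the problems are trivial. Use one relation symbol for each coloured version of a symbol of $\sigma$, and forbid both the patterns and doubly coloured facts. Theorem~\ref{thm:univ} gives a structure $\UU$ whose finite substructures are the $\FF$-free coloured structures.

\subsection{Complexes}
A \emph{sort} is a $\sigma$-structure on $\{1,\dots,k\}$, where $1 \leq k \leq r$. A \emph{complex} is a finite linearly ordered set of vertices, with a family of non-empty subsets of size at most $r$ called \emph{faces}. The family contains all singletons and is closed under non-empty subsets. Each face, listed in increasing order, carries a sort, and its subfaces carry the induced sorts. Two vertices are \emph{neighbours} if they lie in a common face. The sorts define an underlying $\sigma$-structure. Every $\sigma$-structure arises in this way, from the singletons and the sets guarded by its facts.

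A \emph{state} of sort $L$ is an orbit of tuples of distinct elements of $\UU$ which induce $L$ when colours are forgotten. There are finitely many states, and a state restricts to each subface. An assignment $s$ of states to the faces of a complex is \emph{valid} if some map $h$ from the vertices to $\UU$ satisfies $h(X) \in s(X)$ for every face $X$. A complex has a valid assignment iff its underlying structure has an $\FF$-free colouring.

A complex $G$ is \emph{far} over an induced subcomplex $D$ if, for every connected set $C$ of at most $m$ vertices outside $D$, the neighbours of $C$ in $D$ form a face or the empty set. When we glue complexes, we give the union any linear order extending the given ones.

\begin{lemma}\label{lem:valid}
\begin{enumerate}
\item Validity is preserved by pulling back along a map which sends each face, in order, onto a face of the same sort.
\item If two complexes meet in a common face or not at all, an assignment valid on both is valid on their union.
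\item An assignment is valid if it is valid on every induced subcomplex with at most $m$ vertices.
\item Let $G$ be far over $D$, and let $E$ contain $D$ as a subcomplex and share no other vertex with $G$. An assignment valid on $G$ and on $E$ is valid on $G \cup E$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), compose the maps. For (2), move one of the two maps by an automorphism so that they agree on the common face.

For (3), colour the underlying structure as the states prescribe, and attach to each face $X$ a fresh copy of a witness for $s(X)$. The image of a pattern in the resulting structure would involve at most $m/r$ faces and their witnesses. The assignment is valid on the subcomplex which these faces induce, and the corresponding map to $\UU$ extends to the witnesses. So the pattern would map to $\UU$, which is impossible. Hence the structure embeds in $\UU$, and the witnesses ensure that each face lands in its state.

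For (4), let $Z$ be an induced subcomplex with at most $m$ vertices. It is obtained from $Z \cap E$ by attaching, one at a time, the components of $Z \setminus E$ together with their neighbours. Each is a subcomplex of $G$, attached along a face or disjointly. Now use (2) and (3).
\end{proof}

\subsection{Core states}
Consider the families of maps on states, one for each sort, which take valid assignments to valid assignments. They form a finite monoid. Choose a member $e_0$ with smallest image and $e_0 \circ e_0=e_0$. The states in its image are the \emph{core states}; write $A_L$ for those of sort $L$. A \emph{solution} of a complex is a valid assignment of core states. Applying $e_0$ turns any valid assignment into a solution, and leaves core states unchanged. We ignore sorts with $A_L$ empty.

We call rational numbers \emph{names}. A \emph{place} is a pair $(X,L)$, where $X \subseteq \QQ$ and $L$ is a sort of size $|X|$. An $n$-ary \emph{named polymorphism} is a family of maps
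\[ f_{X,L} : A_L^n \to A_L \]
with the following property: for every complex whose vertices are names in their natural order, applying $f$ face by face to $n$ solutions gives a solution. In particular, $f$ commutes with restriction to subfaces. Named polymorphisms are closed under composition, and those of each arity form a compact space.

We call $f$ \emph{canonical} if $f_{X,L}$ does not depend on $X$. It then acts on the solutions of every complex. Unary canonical polymorphisms are bijective, by the choice of $e_0$.

\begin{lemma}\label{lem:canon}
Fix $n$ and $t \geq m$, and let $W$ be a sufficiently large finite set of names. Suppose an $n$-ary family, defined at the places inside $W$, preserves solutions of complexes with at most $m$ vertices from $W$. Then it agrees with a canonical polymorphism inside some $t$-element subset of $W$.
\end{lemma}
\begin{proof}
Ramsey's theorem gives a subset on which $f_{X,L}$ depends only on $L$. These maps preserve all solutions, by Lemma~\ref{lem:valid}(3).
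\end{proof}

\begin{lemma}\label{lem:bij}
Unary named polymorphisms are bijective at every place.
\end{lemma}
\begin{proof}
Suppose one is not injective at $(X,L)$. Translating by automorphisms of $(\QQ,<)$, we find such a polymorphism for every place of sort $L$. A composite of self-maps of a finite set is non-injective if one factor is. So a single polymorphism is non-injective at all places of sort $L$ inside a given finite $W$. Lemma~\ref{lem:canon} now gives a non-injective canonical one, a contradiction.
\end{proof}

\begin{proposition}\label{prop:easy}
If there is a canonical cyclic polymorphism, then $\Col(\FF)$ is in P.
\end{proposition}
\begin{proof}
Turn the input into a complex. Introduce a variable for each face, and a constraint listing the solutions of each induced subcomplex with at most $m$ vertices. By Lemma~\ref{lem:valid}(3), this reduces $\Col(\FF)$ to the constraint satisfaction problem of a finite structure on the disjoint union of the $A_L$. Extend the cyclic polymorphism by a constant value on tuples of mixed sorts, and apply Theorem~\ref{thm:csp}(1).
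\end{proof}

\section{Supports and Links}\label{sec:support}

From now on, assume that there is no canonical cyclic polymorphism. Let $\CC$ be the clone of idempotent named polymorphisms. It makes $A_L$ into an algebra at each place $(X,L)$.

One of these algebras has a projective subfactor. Otherwise, fix a prime $p$ exceeding every $|A_L|$. Theorem~\ref{thm:csp}(2) gives a $p$-ary member of $\CC$ which is cyclic at all places inside any given finite set, and Lemma~\ref{lem:canon} makes it canonical.

Fix a projective subfactor $S/\theta$ at a place $(N,L)$, with $S$ minimal. Thus no proper subuniverse of $S$ meets both classes. Fix $a,b \in S$ in different classes. For $f \in \CC$, let $\xi(f)$ be the coordinate onto which $f$ projects on $S/\theta$.

\subsection{The support}
The group $\mathrm{Aut}(\QQ,<)$ acts on $\CC$. A finite set of names \emph{supports} $\xi$ if $\xi$ is invariant under its pointwise stabilizer. The set $N$ supports $\xi$. Finite supports for this group are closed under intersection \cite{BKL}, so there is a least one, $K \subseteq N$.

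A \emph{copy of $N$} is its image under an automorphism fixing $K$ pointwise. At every copy of $N$, the quotient $S/\theta$ is a projective subfactor with the same function $\xi$.

A place is \emph{outer} if its set of names does not contain $K$. Write $f \approx f'$ if $f$ and $f'$ agree at all outer places. When $K$ is empty there are no outer places, and the conditions on $K$ below are vacuous.

\begin{lemma}\label{lem:fibre}
There is a binary $t \in \CC$ such that, at $(N,L)$,
\[ S = \{ f(a,b) : f \in \CC,\ f \approx t \}. \]
All states in $S$ have the same restriction to $K$, and to each subface not containing $K$. In particular, $K \neq N$.
\end{lemma}
\begin{proof}
We first find binary $t \approx t'$ with $\xi(t)=1$ and $\xi(t')=2$. Suppose there are none. By compactness, $\xi$ is determined on binary operations by their action at finitely many outer places. Hence $S/\theta$ is a quotient of a subalgebra of a finite product of algebras at outer places.

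Consider the projection of this subalgebra to the first factor. Either the quotient map factors through it, or some fibre meets both classes. Fibres are subalgebras, by idempotence. By induction, $S/\theta$ is a quotient of a subalgebra at a single outer place. The names of that place support $\xi$, so they contain $K$, a contradiction.

The set $\{f(a,b) : f \approx t\}$ is a subuniverse of $S$, again by idempotence. It meets both classes, so it is $S$. It follows that the states in $S$ agree on subfaces not containing $K$.

Suppose $a$ and $b$ have different restrictions $a'$ and $b'$ to $K$. Define $f$ to be $t'$ on arguments whose place contains $K$ and whose restriction to $K$ is $(b',a')$, and to be $t$ elsewhere. On any two solutions of a complex, $f$ acts either as $t$ throughout or as $t'$ throughout. So $f \in \CC$. But $f(a,b)$ and $f(b,a)$ both lie in the class of $a$, which is impossible. Hence $a'=b'$, and by idempotence every $f(a,b)$ has this restriction.
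\end{proof}

Write $\gamma$ for the common restriction of $S$ to $K$.

\subsection{The link}
An \emph{$n$-frame} is a complex with $n$ solutions and a name for each vertex, subject to the following conditions.
\begin{itemize}
\item Names are weakly increasing, and distinct within each face.
\item $K$ is a face. Its vertices are their own names, and no other vertex has a name in $K$.
\item The solutions give $K$ the state $\gamma$, and agree on all faces not containing $K$.
\end{itemize}
The faces properly containing $K$ are \emph{free}, and the others are \emph{pinned}. A frame is \emph{plain} if all its names are distinct. The \emph{sum} of frames is obtained by identifying their copies of $K$ and ordering the vertices by name. It is a frame, by Lemma~\ref{lem:valid}(2).

The \emph{link place} $q$ of a free face records its names, its sort and the states of its pinned subfaces. Let $A_q$ be the set of core states with that sort and those restrictions. The \emph{label} of the face consists of $q$ and its $n$ states, which lie in $A_q$.

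An $n$-ary \emph{partial operation} assigns an element of $A_q$ to some of the labels with link place $q$. It \emph{solves} a frame if it is defined on the labels of all free faces and, together with the pinned states, gives a solution. A \emph{link polymorphism} is a total operation which solves all plain frames. Link polymorphisms are closed under composition. By Lemma~\ref{lem:fibre}, each copy of $N$ carries a link place $q$ with $S \subseteq A_q$.

\begin{proposition}\label{prop:link}
\begin{enumerate}
\item Unary link polymorphisms are bijective at every link place.
\item An idempotent link polymorphism preserves $S$ at every copy of $N$, and acts on $S/\theta$ as a projection. The coordinate is the same for all copies.
\end{enumerate}
\end{proposition}
\begin{proof}
We use a patching construction, in the spirit of the mashups of \cite{BM}. Let $w$ be a $k$-ary link polymorphism, and let $f_1 \approx \dots \approx f_k$ be $n$-ary members of $\CC$. Consider arguments at a place properly containing $K$, all of which restrict to $\gamma$ on $K$. The values of $f_1,\dots,f_k$ on them lie in one set $A_q$, so we can apply $w$. On all other arguments, use $f_1$. Call the resulting family $w[f_1,\dots,f_k]$.

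This is a named polymorphism. If $n$ solutions of a complex all give $K$ the state $\gamma$, their images under $f_1,\dots,f_k$ form a plain $k$-frame, which $w$ solves. Otherwise the family acts on them as $f_1$. Taking $k=n=1$ and $f_1$ the identity, we obtain (1) from Lemma~\ref{lem:bij}.

For (2), let $w$ be idempotent, so that the patched operations lie in $\CC$. Fix two copies of $N$. For each of them and each $\bar y \in S^k$, Lemma~\ref{lem:fibre} gives binary $f_1 \approx \dots \approx f_k$ with $f_i(a,b)=y_i$ at that copy. Given idempotent $f$ and $f'$, the operation $f(f'(\bar x_1),\dots,f'(\bar x_j))$ on disjoint tuples of variables yields each of $f$ and $f'$ by identifying variables. Composing all our families in this way, we obtain $n$-ary $F_1 \approx \dots \approx F_k$ such that
\[ F=(F_1,\dots,F_k) : S^n \to S^k \]
is surjective at both copies. In particular, the coordinates $\xi(F_i)$ are distinct.

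Work at either copy. Since $w[F] \in \CC$, the operation $w$ preserves $S$. Put $j=\xi(w[F])$, and let $\psi(\bar y)$ be the class of $w(\bar y)$. Then
\begin{equation}\label{eq:psi}
\psi(F(\bar c)) = c_j/\theta \qquad (\bar c \in S^n).
\end{equation}

We claim that $\psi : S^k \to S/\theta$ is a homomorphism. Let $h \in \CC$ be $l$-ary, and put $H_i = h(F_i(\bar x^1),\dots,F_i(\bar x^l))$, on disjoint blocks of variables. Then $H_1 \approx \dots \approx H_k$. Identifying the blocks turns $w[H]$ into $w[F]$, so $w[H]$ projects onto the $j$th variable of some block $v$. By \eqref{eq:psi} and surjectivity,
\[ \psi(h(\bar y^1,\dots,\bar y^l)) = \psi(\bar y^v) \qquad (\bar y^1,\dots,\bar y^l \in S^k). \]
Constant tuples show that $v=\xi(h)$. This proves the claim.

Fixing all arguments of $\psi$ but one gives a homomorphism $S \to S/\theta$. Either it is constant, or its two fibres are proper subuniverses, which by minimality are the classes of $\theta$. Hence $\psi(\bar y)$ depends only on the classes of the $y_i$. By \eqref{eq:psi}, the class of $c_j$ is therefore a function of the classes of $c_{\xi(F_1)},\dots,c_{\xi(F_k)}$. So $j=\xi(F_i)$ for a unique $i$, and $w$ projects onto coordinate $i$. Since $K$ supports $\xi$, the index $i$ is the same at both copies.
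\end{proof}

Let $w$ be a binary partial operation, and let $q$ be the link place of $S$ at a copy of $N$. Suppose that $e(x)=w(x,x)$ is a bijection of $A_q$, and that $e^{-1}(w(a,b)) \in S$. We then say that $w$ has \emph{value} $0$ or $1$ at this copy, according as $e^{-1}(w(a,b))$ lies in the class of $a$ or of $b$. For ternary $w$, let $w^i(x,y)$ be obtained by putting $y$ in position $i$ and $x$ in the other two positions.

\begin{corollary}\label{cor:frames}
\begin{enumerate}
\item There is a $3$-frame $B_0$ such that, if $w$ solves $B_0$, then $w^1,w^2,w^3$ have values at $N$, and exactly one of these values is $1$.
\item For any copies $N',N''$ of $N$, there is a $2$-frame $B(N',N'')$ such that every operation solving it has a value at $N'$ and the same value at $N''$.
\end{enumerate}
All these frames can be taken to be sums of plain frames.
\end{corollary}
\begin{proof}
The diagonal of a link polymorphism is bijective, by Proposition~\ref{prop:link}(1). Its inverse is one of its powers, and so is a link polymorphism. Composing with this inverse and using Proposition~\ref{prop:link}(2), we see that the conclusions hold for link polymorphisms. Each conclusion involves finitely many labels. By compactness, it follows from solving finitely many plain frames. Take their sum.
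\end{proof}

\section{Hardness I: Precoloured Instances}\label{sec:hard1}

A \emph{copy} of a frame is its image under an induced embedding which preserves names, sorts and states. An assignment is \emph{uniform} on a frame if free faces with the same label receive the same state. It then defines a partial operation.

\begin{lemma}\label{lem:ramsey}
For every $n$-frame $B$ there is an $n$-frame $H$, which is a union of copies of $B$, such that every assignment of states to $H$ is uniform on some copy of $B$.
\end{lemma}
\begin{proof}
Consider frames using only the names of $B$. Encode such a frame as a relational structure on its vertices outside $K$. Each face $X \not\subseteq K$ contributes a fact on $X \setminus K$, listed in increasing order. Its symbol records the names, sort and $n$ states of $X$.

Call a structure over this vocabulary \emph{good} if its facts, together with $K$ and the subfaces they imply, describe a frame. Goodness can fail through a repeated entry, through conflicting descriptions of a face, or through an invalid assignment. By Lemma~\ref{lem:valid}(1), a structure mapping homomorphically to a good one is good. By Lemma~\ref{lem:valid}(2) and (3), a structure which is not good contains a connected one of bounded size which is not good. So Theorem~\ref{thm:univ} provides a structure $\UU'$ whose finite substructures are the good ones.

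Embed $B$ in $\UU'$. Two free faces with the same label lie in the same orbit. To see this, glue witnesses for the two tuples along the tuples themselves. This amounts to gluing two frames along a face, so the result is good. Embedding it in $\UU'$ gives a tuple lying in both orbits.

Now apply Theorem~\ref{thm:univ}(3), and keep only the union of the copies of $B$.
\end{proof}

\begin{theorem}\label{thm:hard1}
$\Ext(\FF)$ is NP-hard. If $K$ is empty, then $\Col(\FF)$ is NP-hard.
\end{theorem}
\begin{proof}
We reduce from positive 1-in-3 satisfiability, with three distinct variables in each clause.

\emph{The clause gadget.} Put $\ell=m+2$ and $N^i_0=N$. For $1 \leq i \leq 3$ and $1 \leq j \leq \ell$, choose copies $N^i_j$ of $N$ whose names outside $K$ are all different and are not used by $B_0$. Put $B^i_j=B(N^i_{j-1},N^i_j)$. By applying automorphisms of $(\QQ,<)$, arrange that the remaining names of each $B^i_j$ are used by none of the other frames. If $B^i_j$ has solutions $\tau_0,\tau_1$, make it a $3$-frame by taking $\tau_1$ as the $i$th solution and $\tau_0$ as the other two.

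Let $B$ be the sum of $B_0$ and all the $B^i_j$, and take $H$ from Lemma~\ref{lem:ramsey}. The $i$th \emph{port} is the subframe of $H$ induced by the vertices with names in $N^i_\ell$. Let $H^i$ be the subframe induced by the vertices whose names occur in $B^i_2,\dots,B^i_\ell$. Its faces all come from the frames $B^i_j$, so we can regard it as a $2$-frame. Names in a common face occur in a common summand of $B$. Hence a path of length at most $m$ which starts in the $i$th port and avoids $K$ stays in $H^i$.

\emph{The variable gadget.} Let $T_0$ be the sum of
\[ H^1,\quad H^2,\quad H^3,\quad B(N^1_\ell,N^2_\ell),\quad B(N^2_\ell,N^3_\ell). \]
Obtain $T$ from $T_0$ by Lemma~\ref{lem:ramsey}.

\emph{The instance.} Take a copy $T_x$ of $T$ for each variable $x$, all sharing $K$. For each clause $(x_1,x_2,x_3)$, consider every choice of a copy of $T_0$ in each $T_{x_i}$. For each choice, add a fresh copy of $H$, and identify its $i$th port with the corresponding part of the $i$th chosen copy. Order the vertices by name. This gives a complex $I$ of linear size, with prescribed states on its pinned faces. We claim that the formula is satisfiable iff $I$ has a solution extending these states.

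Suppose the formula is satisfied. On $T_x$ use the first solution if $x$ is false, and the second if $x$ is true. On the copies of $H$ for a clause whose true variable is $x_j$, use the $j$th solution. These assignments agree on the ports.

By Lemma~\ref{lem:valid}(2) and (3), it suffices to check validity on subcomplexes induced by $K$ and a connected set $Z$ of at most $m$ other vertices. If $Z$ meets no $T_x$, it lies in one copy of $H$. Otherwise each of its vertices outside the variable gadgets lies in some $H^i$, and is joined to the $i$th port within that copy of $H$. Send this vertex to its counterpart in the chosen copy of $T_0$. The resulting map preserves faces and states, and its image lies in one $T_x$. Validity follows from Lemma~\ref{lem:valid}(1).

Conversely, take a solution extending the pinned states. In each $T_x$ choose a copy of $T_0$ on which it is uniform. The resulting partial operation has the same value at $N^1_\ell$, $N^2_\ell$ and $N^3_\ell$. Give this value to $x$.

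For a clause, take the copy of $H$ attached to the three chosen copies of $T_0$. Inside it, take a copy of $B$ on which the solution is uniform, with partial operation $w$. Then $w^i$ solves every $B^i_j$, so its values at $N$ and $N^i_\ell$ agree. The faces which determine the latter value lie in the $i$th port, so that value is the one given to $x_i$. Since $w$ solves $B_0$, exactly one variable of the clause is true. This proves the claim.

Finally, attach to each pinned face a witness for its state, and precolour this witness completely. A solution extending the pinned states gives an $\FF$-free extension of the precolouring. Conversely, an $\FF$-free extension embeds in $\UU$. This gives a valid assignment with the pinned states, to which we apply $e_0$. If $K$ is empty, no face is pinned and no precolouring is needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Add a relation symbol for each way of precolouring a fact, and patterns which forbid disobeying these marks. This gives $\FF'$ such that both $\Col(\FF')$ and $\Ext(\FF')$ are polynomial-time equivalent to $\Ext(\FF)$. Apply Proposition~\ref{prop:easy} or Theorem~\ref{thm:hard1} to $\FF'$.
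\end{proof}

\section{Sparse Covers and Restoration}\label{sec:restore}

For the rest of the proof, let $r=2$, so that faces are vertices and edges. A problem $\Col(\FF)$ may have symmetries which prevent any gadget from forcing a prescribed colouring. We shall show that a gadget can nevertheless ensure that the prescribed colouring can be \emph{restored}.

\subsection{Sparse families}
Consider a family of induced subcomplexes, called \emph{blocks}, which covers all faces of a complex. Let $D$ be a block. A set $\DD$ of other blocks is \emph{connected outside $D$} if it is connected by the relation of sharing a vertex outside $D$. Its \emph{trace} is the set of vertices of $D$ lying in its members. The family is \emph{sparse} if every such $\DD$ with at most $m+2$ members has a trace which is a face or empty.

\begin{lemma}\label{lem:sparse}
\begin{enumerate}
\item A complex with a sparse family is far over each block $D$. This remains true after arbitrary complexes, with fresh new vertices, are attached to the other blocks.
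\item If a complex has a sparse family, and each member has a sparse family of its own, then all these smaller blocks together form a sparse family.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Two blocks meet in a face or not at all, so attachments add no edge inside $D$. Let $C$ be a connected set of at most $m$ vertices outside $D$. Take a spanning tree of $C$, and edges joining it to any three, or fewer, of its neighbours in $D$. Assign each of these edges to a block which contains it or whose attachment contains it. We obtain at most $m+2$ blocks, connected outside $D$, so the chosen neighbours form a face. As faces have at most two vertices, the same holds for all the neighbours.

(2) Let $D$ be a small block of the large block $M$, and let $\DD$ be connected outside $D$. Group the other large blocks which contribute to $\DD$ into classes connected outside $M$. Each class has its trace on $M$ inside a face, and hence inside a small block of $M$. If that small block is $D$, the class accounts for all of $\DD$ and we are done. Otherwise replace the members of $\DD$ in each class by that small block. The resulting set of blocks of $M$ is connected outside $D$, is no larger than $\DD$, and has at least the same trace.
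\end{proof}

A \emph{marked complex} is a complex with one solution and with weakly increasing names, distinct within each face. The \emph{mark} of a face consists of its names, sort and state. The next proof follows the partite method of Ne\v{s}et\v{r}il and R\"odl \cite{NR}.

\begin{lemma}\label{lem:sparseramsey}
Let $B$ be a disjoint union of finitely many marked complexes, its \emph{parts}, and let $d \geq 2$. There is a marked complex $H$ with a sparse family of blocks such that, for every $d$-colouring of the faces, there is a copy of $B$ whose parts are blocks and on which the colour depends only on the mark.
\end{lemma}
\begin{proof}
Start from $B$ with its parts as blocks. We repeatedly replace the current marked complex $M$ by a union of copies of $M$, in one of two ways.

\emph{Gluing along vertices.} Form the structure whose elements are the vertex marks, and whose only fact lists the marks of the vertices of $M$. Apply Lemma~\ref{lem:cover} with $g=m+3$ and $\delta=1/d$, and put a copy of $M$ on each fact. The copies form a sparse family, whose traces have at most one vertex. By Lemma~\ref{lem:cover}(1), every $d$-colouring of the vertices depends only on the marks in some copy.

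The result has a second property. Given an edge mark $x$, say that the two ends of an $x$-edge lie on sides $0$ and $1$, in the order of their names. For any linear order on the vertices, half of the fibre for one side precedes half of the fibre for the other. So in some copy of $M$, all $x$-edges point the same way in that order.

\emph{Gluing along $x$-edges.} First glue along vertices, obtaining $M'$. Add paths of more than $m+3$ edges, all marked $x$, until the bipartite graph $F$ of $x$-edges is connected. Take the new edges as blocks. No set of $m+2$ blocks traverses a new path, so sparseness is preserved. Validity is preserved by Lemma~\ref{lem:valid}(4). Call the result $M''$.

Apply Theorem~\ref{thm:girth} to $F$, with $d^2$ colours and $g=m+3$. Lift each copy $\varphi$ of $F$ by sending $v$ to $(\varphi(v),\mathrm{side}(v))$. Complete each lifted copy to a copy of $M''$, using fresh vertices.

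We check that these copies form a sparse family whose non-empty traces are vertices or $x$-edges. Take a copy $D$ and a set $\DD$ as in the definition, with non-empty trace. Their projections lie in a forest of copies, whose union is bipartite. Fix a bipartition of that union which agrees with the sides of $D$. Since $F$ is connected, the sides of each copy agree with this bipartition everywhere or nowhere. Copies whose lifts meet behave alike, so all members of $\DD$ agree with it. Hence the projections of the members of $\DD$ are still connected outside the projection of $D$. In a forest of copies, such a set meets $D$ within a vertex or an edge of $F$, as required. In particular, the copies of $M''$ do not conflict on any face.

Now colour the $x$-edges with $d$ colours. Order the vertices of the graph from Theorem~\ref{thm:girth}. Give an edge $v<v'$ the pair of colours of its two lifts, using a default colour for an absent lift. Some copy of $F$ is monochromatic for these pairs. The corresponding copy of $M''$ contains a copy of $M$ whose $x$-edges all point the same way, and these edges have the same colour.

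\emph{Validity.} Suppose that, after one of these gluings, the marks are invalid on a minimal induced subcomplex $Z$. It is connected, has at most $m$ vertices, and lies in no single copy. Take an edge of $Z$ and a copy $D$ containing it. By the proof of Lemma~\ref{lem:sparse}(1), each component of $Z \setminus D$ is attached to $D$ along a vertex or an $x$-edge. By minimality and Lemma~\ref{lem:valid}(2), $Z \cap D$ is that attachment, so the chosen edge is an $x$-edge. For vertex gluing this is already a contradiction. For edge gluing, it shows that every edge of $Z$ is an $x$-edge. Then $Z$ maps onto a single $x$-edge, contradicting Lemma~\ref{lem:valid}(1).

To finish, glue along each edge mark of $B$ in turn, and finally along vertices. The blocks remain sparse by Lemma~\ref{lem:sparse}(2). Given a colouring, pass to the appropriate copies in reverse order.
\end{proof}

\subsection{Restoration}

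\begin{proposition}\label{prop:restore}
Let $\kappa$ be a solution of a complex $D$. There is a complex $G$, far over $D$ and with a solution extending $\kappa$, which has the following property. Let $E$ be any complex containing $D$ as a subcomplex and sharing no other vertex with $G$. If $G \cup E$ has a solution, then $E$ has a solution extending $\kappa$.
\end{proposition}
\begin{proof}
Suppose not. Then, for every $G$ which is far over $D$ and has a solution extending $\kappa$, there is a \emph{counterexample} $E$: the union $G \cup E$ has a solution, but $E$ has none extending $\kappa$.

Let $t=\max(m,|D|)$, and take $W$ as in Lemma~\ref{lem:canon} for unary families. Let $B$ have one part for each complex on at most $t$ names from $W$, with each of its solutions. Take $H$ from Lemma~\ref{lem:sparseramsey}, with as many colours as there are states. We shall attach counterexamples to blocks of $H$, one at a time, so that the resulting complex $H'$ always has a solution.

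Take a solution of $H'$. On some copy of $B$ it depends only on the marks. It therefore defines a unary family on $W$ which preserves solutions of small complexes. By Lemma~\ref{lem:canon}, this family agrees with a canonical polymorphism $e$ on some $t$ names. A block isomorphic to $D$, marked by $\kappa$ and using these names, then has the states $e \circ \kappa$. The inverse of $e$ is a canonical polymorphism. Applying it gives a solution of $H'$ which is $\kappa$ on this block.

Consequently no counterexample has yet been attached to this block. By Lemma~\ref{lem:sparse}(1), $H'$ is far over it. So we can take $G=H'$ and attach a counterexample, and the result still has a solution. This process never stops, although $H$ has finitely many blocks.
\end{proof}

We call such a $G$ a \emph{clamp} for $(D,\kappa)$. By Lemma~\ref{lem:valid}(4), any solution of $E$ which extends $\kappa$ extends in turn to the clamp. Thus the restored solution can always be taken on the whole of $G \cup E$.

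\section{Hardness II: Binary Vocabularies}\label{sec:hard2}

If $K$ is empty, Theorem~\ref{thm:hard1} already shows that $\Col(\FF)$ is NP-hard. Since $K \neq N$ and $|N| \leq 2$, the remaining case is $K=\{u\}$. The free faces are now the edges at $u$.

\subsection{The link as a finite structure}
For a finite set of names $W \ni u$, define a finite structure $\LL_W$. Its elements are the pairs $(q,c)$, where $q$ is a link place inside $W$ and $c \in A_q$. It has a unary relation for each link place. It also has a relation for each plain $1$-frame with names in $W$ and at least one free face. This relation lists the states on the free faces in all solutions which extend the pinned states. No fact has a repeated entry.

Let $W_0$ contain the names of $B_0$, and put $\LL_0=\LL_{W_0}$. The constraint satisfaction problem of $\LL_0$ is NP-hard. Indeed, for each clause of a 1-in-3 formula, introduce a variable for each label of $B_0$, with constraints saying that these variables solve its plain summands. At the link place of $S$ over $N$, identify the variables for $(b,a,a)$, $(a,b,a)$ and $(a,a,b)$ with the three variables of the clause. Share the variables for $(c,c,c)$ among all clauses. Projections give completeness, and Corollary~\ref{cor:frames}(1) gives soundness.

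By Proposition~\ref{prop:link}(1) and compactness, there is $W \supseteq W_0$ such that every endomorphism of $\LL_W$ is bijective on $\LL_0$. Let $\rho$ retract $\LL_W$ onto a core $\LL$. Then $\rho$ fixes $\LL_0$ pointwise. Put $g=m^2$, and take $\pi : \Phi \to \LL$ from Lemma~\ref{lem:cover}.

Let $\Psi$ be an instance of $\LL_W$ of girth greater than $g$, in which each variable has one link place. We \emph{realize} it as a complex. Take the vertex $u$, and for each variable a vertex joined to $u$ by an edge of the appropriate sort. For each constraint take a copy of its frame, identifying $u$ with $u$ and its neighbours with the variables. Order the vertices by name.

The faces among any $m$ vertices come from at most $g$ frames, and these are glued in a tree-like way along faces. By Lemma~\ref{lem:valid}, the homomorphisms $\Psi \to \LL_W$ are therefore exactly the solutions of the realization which extend its pinned states. For the same reason, the pinned faces and their states form a complex with a solution. We call this the \emph{pinned part}; the vertex $u$ is isolated in it.

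\subsection{The reduction}
Clamps will restore the pinned states near any one constraint. Different restorations might, however, give different states to the same variable. To compare them, we prepare tests which are initially switched off.

\begin{theorem}\label{thm:hard2}
If $r=2$ and $K=\{u\}$, then $\Col(\FF)$ is NP-hard.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:csp}(3), it suffices to reduce from instances $J$ of $\LL_0$ of girth greater than $g$. We may assume that each variable occurs in a constraint given by a frame, and has one link place.

Add a copy $\Phi_0$ of $\Phi$, and choose in it an element $z_c$ over each $c \in \LL_0$. For every variable $v$ of $J$ and every element $c$ at its link place, add a further copy $\Phi_{v,c}$, called a \emph{test}. In this copy choose, at pairwise distance greater than $g$, one element over each $c' \in \LL_0$ and a second element over $c$. Identify them with the $z_{c'}$ and with $v$, respectively. These are the \emph{terminals} of the test. The combined instance still has girth greater than $g$.

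Realize this instance. Then \emph{switch off} every test, by deleting the edges from $u$ to its non-terminal variables. For each constraint $C$ of $J$ given by a frame, let $D_C$ be the pinned part of the union of $C$, $\Phi_0$ and all tests of the variables of $C$. Attach a clamp to each $D_C$ with its pinned states. Call the result $I$. Only finitely many isomorphism types of $D_C$ occur, so $I$ can be built in polynomial time. We show that $I$ has a solution iff $J \to \LL_0$.

Suppose $J \to \LL_0$. Use this homomorphism on $J$, use $\pi$ on $\Phi_0$, and use the pinned states elsewhere. The pinned part of each test is far over $u$ and its terminals, and each clamp is far over its $D_C$. By Lemma~\ref{lem:valid}(4), we obtain a solution of $I$.

Conversely, suppose $I$ has a solution. We claim that we can switch on one test for each variable, one variable at a time, while keeping a solution.

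Let $v$ be the next variable, and let $C$ be a constraint containing it. By Proposition~\ref{prop:restore}, the current complex has a solution $s$ with the pinned states on $D_C$. On $\Phi_0$ it gives a homomorphism to $\LL_W$, whose composite with $\rho$ is $e \circ \pi$ for an automorphism $e$ of $\LL$. Since $\rho$ fixes $\LL_0$ and preserves link places, the edge from $u$ to $z_{c'}$ has state $e(c')$ for every $c' \in \LL_0$. The edge from $u$ to $v$ has state $e(c)$ for a unique $c$.

Switch on $\Phi_{v,c}$, and give its edges at $u$ the states $e \circ \pi$. This is a solution of the realization of the test, and it agrees with $s$ on all faces already present. That realization is far over the star formed by $u$ and the terminals. Hence the new assignment is valid on the complex without its clamps, by Lemma~\ref{lem:valid}(4). The states on every $D_{C'}$ and on every clamp are unchanged. So the same lemma shows that it is valid with the clamps too. This proves the claim.

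Let $\Phi_{v,c(v)}$ be the test switched on for $v$. Take a constraint $C$ of $J$, and restore the pinned states on $D_C$ in the final complex. For each variable $v$ of $C$, the resulting solution, followed by $\rho$, has the form $e_v \circ \pi$ on $\Phi_{v,c(v)}$. The automorphisms $e_v$ agree on $\LL_0$, because the tests share the terminals $z_{c'}$. Call their common restriction $e$. The edge from $u$ to $v$ has state $e(c(v))$, and these states satisfy $C$. As $e$ is an automorphism of $\LL_0$, so do the elements $c(v)$. Thus $v \mapsto c(v)$ is a homomorphism $J \to \LL_0$.
\end{proof}

Theorem~\ref{thm:main} now follows from Proposition~\ref{prop:easy} and Theorems~\ref{thm:hard1} and~\ref{thm:hard2}.

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
The statement for $\Col(\FF)$ follows from Theorem~\ref{thm:main}. Write a GMSNP problem as an irredundant union of problems $\Col(\FF_i)$. If all of these are in P, so is the union. Otherwise some $\Col(\FF_i)$ is NP-hard. Choose a structure $I_0$ belonging to it and to none of the others. Each of these classes is closed under disjoint unions and substructures. So $I \mapsto I \sqcup I_0$ reduces $\Col(\FF_i)$ to the union.
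\end{proof}

\section{Further Directions}

\textbf{Higher arities.}
Theorem~\ref{thm:hard1} leaves one case of the full GMSNP dichotomy open: arity at least three, with every projective subfactor having non-empty support. Our argument uses arity two in two places. Lemma~\ref{lem:sparseramsey} would need a girth Ramsey theorem for complexes whose faces overlap in more than one vertex. The tests of Section~\ref{sec:hard2} would need an analogue for links which are not vertex-colouring problems.

\textbf{Resource bounds.}
Within the tractable class, one can ask which problems are decided by the coKleisli morphisms of the pebbling comonad of \cite{AS}. Proposition~\ref{prop:link} suggests looking for a criterion in terms of affine subfactors and their supports.

\subsection*{Concluding remarks}
For colourings of elements, the passage between logic and finite constraint satisfaction rests on covers of large girth. For colourings of tuples there is a second ingredient, the set of elements to which a piece of information is tied. Least supports identify this set, and so tell a reduction what to share and what to spread apart.

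\end{document}
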